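\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\OO}{\mathcal{O}}

\title{Algebraic Cycles on Fibers of Bounded Height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in a smooth projective family over $\Qb$, the fibers of bounded height which carry extra algebraic cycles are not Zariski dense, with no restriction on their degrees. In particular, over a curve there are only finitely many of them. The proof studies the horizontal section through a cycle class modulo many primes at once. The bound we obtain is exponential in the height, which is optimal in general. It is polynomial for Lefschetz pencils of surfaces of degree at least five.
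\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a smooth irreducible locally closed subvariety, of dimension $n\geq 1$, of a projective space over $\Qb\subseteq\mathbb{C}$, and let $h$ be the absolute logarithmic Weil height. Let $f:X\to S$ be smooth and projective, of pure relative dimension $d$. We call $s\in S(\Qb)$ \emph{exceptional} if some power $X_s^{\nu}$ carries an algebraic cycle whose cohomology class has an infinite orbit under $\pi_1(S(\mathbb{C}),s)$. A cycle class with a finite orbit remains a Hodge class on all the fibers \cite[\S4.1]{De}. So, by the Lefschetz $(1,1)$ theorem, every point at which the Picard number jumps is exceptional. The exceptional points can be dense in $S(\mathbb{C})$, as the CM points of a modular curve are.

Andr\'e proved that there are points of $S(\Qb)$ which are not exceptional \cite[Th\'eor\`eme 5.2]{An2}. Maulik and Poonen showed that the Picard number jumps on a $p$-adically nowhere dense part of the locus of good reduction \cite{MP}. Recently Baldi, Binyamini and Urbanik proved that even the Hodge generic algebraic points are dense \cite{BBU}. More is known for points of bounded \emph{degree}. On a curve, only finitely many of these are exceptional, by the theorem of Cadoret and Tamagawa \cite{CT}. For endomorphisms in an abelian scheme, Masser placed the exceptional points of bounded degree and height on a hypersurface whose degree is polynomial in the two bounds \cite{Mas}.

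These results leave open the distribution of the exceptional points of bounded \emph{height} and arbitrary degree. For a curve in $\mathbb{G}_m^N$ which lies in no proper coset, the infinitely many points with multiplicatively dependent coordinates all have bounded height \cite[Theorem 1]{BMZ}. Habegger showed that the analogous bound fails for curves in a product of two modular curves \cite{Ha}. Kisin and Mocz deduced from the Mumford--Tate conjecture that an isogeny class of abelian varieties has finitely many members of bounded height \cite{KM}. One is led to ask whether the whole exceptional locus, in an arbitrary family, has such a Northcott property.

Our main result, Theorem \ref{main}, says that it does. There is a constant $c$, depending only on the family, such that for every $B\geq0$ the exceptional points with $h(s)\leq B$ lie on a hypersurface which does not contain $S$ and has degree at most
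$$
\exp(c(B+1)).
$$
On a curve there are therefore finitely many such points. For example, in a family over an open subset of the line the Picard number jumps at only finitely many roots of unity, and at only finitely many of the numbers $2^{1/j}$. The exponential growth cannot be improved (Remark \ref{sharp}).

The bound becomes polynomial when extra cycles are unlikely. A conjecture of de Jong predicts that only finitely many members of a Lefschetz pencil of surfaces of degree at least $5$ in $\mathbb{P}^3$ have Picard number greater than $1$ \cite[Conjecture 3]{BKU}. For a pencil over $\Qb$, we show that the number of these of height at most $B$ is bounded by a polynomial in $B$ (Corollary \ref{pencil}). This makes the conjecture for such a pencil equivalent to a bound on the height, which we do not prove. Our results apply to all Hodge classes on abelian varieties, but not to arbitrary Hodge classes, since we need the action of Frobenius.

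The idea is the following. Modulo a large prime $p$, a cycle class and the horizontal section through it lie in a step of the conjugate filtration, and this step is defined by equations of degree $O(p)$. Powers of these equations make a determinant of Taylor coefficients divisible by high powers of many primes. Since $\sum\log p/p$ diverges, this divisibility outweighs any fixed bound on the height. Determinants of this kind were introduced by Laurent \cite{La}, and the divergent sum plays the same role as in Gallagher's larger sieve \cite{Ga}. The use of a differential equation modulo almost all primes in a transcendence argument goes back to the Chudnovskys \cite{CC}; see also \cite{Bo}. Matsusaka \cite{Mat} and Bachmann \cite{Ba} have recently used the drop in rank of one matrix modulo all the primes of an interval, as we do in \S\ref{unlikely}. Lam and Litt \cite{LL} used Frobenius to study the denominators of the horizontal section through a cycle class.

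The paper is arranged as follows. In \S2 we recall what we need about the Gauss--Manin connection and Frobenius, and fix the notation. In \S3 we bound the heights of the Taylor coefficients of horizontal sections. In \S4 we bound the degree of the conjugate filtration and locate the cycle classes with respect to it. The zero estimate is in \S5. In \S6 we combine these, treating first the unlikely case and then the general one, and arrive at Theorem \ref{main}.

\section{The Gauss--Manin connection and Frobenius}

Until \S\ref{powers} the base is an open subset of affine space. We allow disconnected fibers, so that the general case will reduce to this one.

\subsection{The differential equation}\label{setup}

Let $K$ be a number field, $y=(y_1,\dots,y_n)$ and $0\neq\Delta\in\OO_K[y]$. Put $\mathcal{U}:=\operatorname{Spec}\OO_K[y,\Delta^{-1}]$. Let $f:\mathcal{X}\to\mathcal{U}$ be smooth and projective of pure relative dimension $d$, and let $X\to U$ be its base change to $K$. Fix $k\geq1$ and let
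$$
V:=R^{2k}f_*\Omega^{\bullet}_{\mathcal{X}/\mathcal{U}},
$$
with its Hodge filtration $F^{\bullet}$. After replacing $\Delta$ by a multiple, we assume that it is divisible by the discriminant of $K$, that all the relative Hodge and de Rham cohomology sheaves are free, and that the Hodge spectral sequence degenerates. We call a prime $p$ \emph{good} if $\Delta$ is non-zero modulo every prime of $K$ above $p$. Good primes are unramified in $K$.

Fix a basis of $V$, with coordinates $u=(u_1,\dots,u_r)$. After replacing $\Delta$ by a power, the horizontal sections are the solutions of
$$
\Delta\,\partial_i u=G_iu\qquad(1\leq i\leq n),
$$
where $\partial_i=\partial/\partial y_i$ and the $G_i$ are matrices over $\OO_K[y]$.

The letter $c$ denotes a positive constant which depends only on these data and may change from line to line. Differentiating the equation gives $\Delta^{|\alpha|}\partial^{\alpha}u=G_{\alpha}u$, where $G_\alpha$ is a matrix over $\OO_K[y]$ of degree at most $c|\alpha|$. So the formal horizontal section through $\lambda\in V_s$ is, in the coordinates $t=y-s$,
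\begin{equation}\label{taylor}
u_\lambda(t)=\sum_{\alpha}\frac{G_\alpha(s)\lambda}{\alpha!\,\Delta(s)^{|\alpha|}}\,t^{\alpha}.
\end{equation}

\subsection{Frobenius and the conjugate filtration}

Let $\kappa$ be a perfect field of characteristic $p$ over $\OO_K$. On $\mathcal{U}_\kappa$, let $C\subseteq V_\kappa$ be the image of $R^{2k}f_*\tau_{\leq k}\Omega^{\bullet}$. Under our assumptions the conjugate spectral sequence degenerates, and $C$ is a horizontal sub-bundle whose formation commutes with base change \cite[\S3]{Ka1}, \cite[\S2.3]{Ka2}.

Let $W$ be the ring of Witt vectors of $\kappa$, with Frobenius $\sigma$, and let $z\in\mathcal{U}(W)$. Comparison with crystalline cohomology gives an injective $\sigma$-linear map $\varphi$ on $V_z$, with $p^{2k}V_z\subseteq\varphi(V_z)$. We denote images in $V_z/pV_z$ by a bar. Mazur's theorem \cite[Theorem 8.26]{BO} states that
\begin{equation}\label{mazur}
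C_z=\overline{V_z\cap p^{-k}\varphi(V_z)},\qquad
\overline{F^{k+1}V_z}=\overline{\varphi^{-1}(p^{k+1}V_z)}.
\end{equation}

\subsection{Admissible classes}

Let $Y$ be smooth, projective and equidimensional over $\Qb$, with a model over a sufficiently large number field $L$. For almost all primes $\pp$ of $L$, with residue characteristic $p$, we have a Frobenius $\varphi_\pp$ on $H^*_{dR}(Y/L)\otimes L_\pp$.

\begin{definition}
A class $\lambda\in H^{2k}_{dR}(Y)$ is \emph{admissible} if it is a Hodge class in $H^{2k}(Y(\mathbb{C}),(2\pi i)^k\mathbb{Q})$ and $\varphi_\pp\lambda=p^k\lambda$ for almost all $\pp$. A subspace of $H^j_{dR}(Y)$ is \emph{admissible} if its complexification is that of a rational sub-Hodge structure and it is stable under almost all $\varphi_\pp$.
\end{definition}

Classes of algebraic cycles are admissible, and so are all Hodge classes on abelian varieties \cite[\S4]{Og}.

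Fix an ample class on $Y$. The cup product and the Lefschetz decomposition, with the usual signs, give a bilinear form $\langle\,,\rangle$ on $H^j_{dR}(Y)$. Up to a scalar it polarizes the Hodge structure, and $\langle\varphi_\pp a,\varphi_\pp b\rangle=p^j\sigma\langle a,b\rangle$. In a family we use a relatively ample class, so that the form is horizontal.

\begin{lemma}\label{hodge}
Let $Y$ be a fiber of a smooth projective family over a smooth connected variety, all defined over $\Qb$.

{\rm (i)} If $M\subseteq H^j_{dR}(Y)$ is admissible, then so is $M^{\perp}$, and $H^j_{dR}(Y)=M\oplus M^{\perp}$.

{\rm (ii)} The monodromy invariants in $H^j(Y)$ form an admissible subspace.

{\rm (iii)} If a rational subspace of $H^{2k}(Y)$ consists of Hodge classes and is stable under a subgroup of finite index of the monodromy group, then its elements have finite orbits.
\end{lemma}

\begin{proof}
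A polarization is non-degenerate on a sub-Hodge structure, which gives (i). The invariants are the image of the cohomology of a smooth compactification of the total space \cite[Th\'eor\`eme 4.1.1]{De}, so (ii) follows from the functoriality of Frobenius. In (iii) the subgroup preserves a lattice and a definite form on the subspace.
\end{proof}

{\bf Notation.} An \emph{exceptional class} is an admissible $\lambda\in V_s$, with $s\in U(\Qb)$, whose monodromy orbit is infinite. We call $s$ its \emph{base point}.

Let $\mathcal{P}(N,e)\subseteq\Qb[y,u]$ be the space of polynomials which have degree at most $N$ in $y$ and are homogeneous of degree $e$ in $u$. For $\lambda\in V_s$ we put
$$
P_\lambda:=P(s+t,u_\lambda(t))\in\Qb[[t]].
$$
Let $I_\lambda$ be the ideal generated by those $P$, homogeneous in $u$, for which $P_\lambda=0$. It is the kernel of the map $P\mapsto P(s+t,x\,u_\lambda(t))$ to $\Qb[[t]][x]$, so it is prime. Let $Z_\lambda\subseteq\mathbb{A}^{n+r}$ be its zero set. By analytic continuation, the fiber of $Z_\lambda$ over $s$ contains the monodromy orbit of $\lambda$.

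\section{Taylor coefficients of horizontal sections}

The estimates of this section are familiar from the theory of $G$-functions \cite[Chapters IV and V]{An1}. We need them with constants that do not depend on the degree of the base point.

\subsection{Denominators}

\begin{proposition}\label{gauss}
If $p$ is good and $\alpha\neq0$, then the coefficients of $p^{2k\lfloor\log_p|\alpha|\rfloor}G_\alpha/\alpha!$ are integral at the primes above $p$.
\end{proposition}

\begin{proof}
We use Dwork's argument \cite[\S3]{Ka3}. Embed $\OO_K$ in $W=W(\overline{\mathbb{F}}_p)$ by means of a prime above $p$. Let $z\in\mathcal{U}(W)$, and let $\Psi(t)$ be the fundamental matrix of solutions at $z$ with $\Psi(0)=1$. For the lifting $t_i\mapsto t_i^p$, the Frobenius of $V\otimes W[[t]]$ has a matrix $\Phi(t)$ with entries in $W[[t]]$. Since it is horizontal,
$$
\Psi(t)=\Phi(t)\,\Psi^{\sigma}(t_1^p,\dots,t_n^p)\,\Phi(0)^{-1}.
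$$
The matrix $p^{2k}\Phi(0)^{-1}$ is integral, and by (\ref{taylor}) so are the coefficients of $\Psi$ of degree less than $p$. By induction on $j$, the coefficients of $p^{2kj}\Psi$ of degree less than $p^{j+1}$ are integral. Thus the polynomial matrix in the statement takes integral values on $\mathcal{U}(W)$. As $\mathcal{U}(\overline{\mathbb{F}}_p)$ is Zariski dense in affine space, its coefficients are integral.
\end{proof}

\subsection{Heights}

\begin{proposition}\label{height}
There is a constant $c_1$ with the following property. Let $s\in U(\Qb)$, $\lambda\in V_s$, $e\geq1$ and $N\geq D\geq1$. Consider the projective point whose coordinates are $1$ and the coefficients of degree less than $D$ of the series $P_\lambda$, where $P$ runs over the monomials in $\mathcal{P}(N,e)$. Its height is at most
$$
c_1\big(N(h(s)+1)+D\log e\big)+O(1),
$$
where $O(1)$ depends on $s,\lambda,e$ but not on $N,D$.
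\end{proposition}

\begin{proof}
Let $L\supseteq K$ be a field of definition of $s$ and $\lambda$. For a place $v$ of $L$, let $|\cdot|_v$ extend the usual absolute value on $\mathbb{Q}$, let $n_v:=[L_v:\mathbb{Q}_v]/[L:\mathbb{Q}]$, and put
$$
\rho_v:=\max(1,|s_1|_v,\dots,|s_n|_v,|\Delta(s)|_v^{-1}).
$$
Then $\sum_v n_v\log\rho_v\leq c(h(s)+1)$.

Suppose that $v$ is archimedean. Then $\Delta(s+t)$ has no zero on the closed polydisk of radius $(2\rho_v)^{-c}$, so $u_\lambda$ is holomorphic in a neighborhood of it. By Cauchy's inequality our coordinates are at most $O(1)(2\rho_v)^{cN}$.

Suppose that $v$ lies above $p$. A coefficient of degree less than $D$ of a monomial of degree $e$ in $u_\lambda$ is a sum of products of $e$ coefficients of (\ref{taylor}), whose indices satisfy $|\alpha_1|+\dots+|\alpha_e|<D$. The $i$-th largest of the $|\alpha_j|$ is at most $D/i$. Hence our coordinates are at most
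$$
\max(1,|\lambda|_v)^e\,\rho_v^{cN}\,p^{w_p},
$$
where $w_p=D$ for the finitely many primes which are not good, and
$$
w_p=2k\sum_{i\leq\min(e,D)}\lfloor\log_p(D/i)\rfloor
$$
for the others, by Proposition \ref{gauss}. Chebyshev's bound $\sum_p\lfloor\log_px\rfloor\log p\leq2x$ gives $\sum_pw_p\log p\leq cD(1+\log e)$. The proposition follows by summing over $v$.
\end{proof}

\section{The conjugate filtration modulo large primes}

\subsection{The degree of $C$}

\begin{proposition}\label{degree}
There is an integer $c_2\geq1$ with the following property. For almost all primes of $K$, with residue field $\kappa$ of characteristic $p$, there are linear forms in $u$, with coefficients in $\kappa[y]$ of degree at most $c_2p$, whose common kernel at every point of $\mathcal{U}_\kappa$ is the fiber of $C$.
\end{proposition}

\begin{proof}
The line bundle $\det C$ is trivial, since $\mathcal{U}_\kappa$ is open in affine space. Choose a generator $\omega$ whose Pl\"ucker coordinates are polynomials without a common factor. We take as our forms the coordinates of $\omega\wedge u$. It is enough to show that the degree of $\omega$ in each variable, say $y_1$, is at most $cp$. By Gauss's lemma, this is the degree of the map given by $\omega$ on the projective line over $\kappa(y_2,\dots,y_n)$.

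Let $K'$ be an algebraic closure of $K(y_2,\dots,y_n)$, and restrict the family to the corresponding curve $U'\subseteq\mathbb{P}^1_{K'}$. By semistable reduction \cite[Chapter II]{KKMS}, there are a smooth connected projective curve $T$, a finite map $\tau:T\to\mathbb{P}^1_{K'}$, and a projective semistable family $\overline{f}$ over $T$ which extends the pull-back of our family to $\tau^{-1}(U')$. Use logarithmic poles over the complement of $\tau^{-1}(U')$. The sheaves
$$
\mathcal{H}^{a,b}:=R^b\overline{f}_*\Omega^a(\log),\qquad \mathcal{V}:=R^{2k}\overline{f}_*\Omega^{\bullet}(\log)
$$
are locally free \cite{St1}, \cite[\S2]{St2}. Our basis of $V$ gives an inclusion $\mathcal{V}\subseteq\OO_T(E)^r$ for some effective divisor $E$.

We spread out all of this over a finitely generated $\OO_K[y_2,\dots,y_n]$-subalgebra of $K'$, so that these properties persist, and the sheaves commute with base change. By Chevalley's theorem, for almost all primes of $K$ this algebra has a homomorphism to an algebraic closure of $\kappa(y_2,\dots,y_n)$, compatible with the map from $\OO_K[y_2,\dots,y_n]$. We make this base change, which preserves the degrees of $\tau$, $E$ and $\mathcal{H}^{a,b}$.

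By the logarithmic Cartier isomorphism \cite[Theorem 4.12]{Kato}, the $E_2$-terms of the conjugate spectral sequence of $\overline{f}$ are the Frobenius pull-backs of the $\mathcal{H}^{a,b}$. They are locally free and the differentials vanish on a dense open set, so the sequence degenerates. Therefore $\tau^*C$ extends to a subsheaf of $\mathcal{V}$ of degree $p\sum_{a\leq k}\deg\mathcal{H}^{a,2k-a}$. The saturation of this subsheaf in $\OO_T(E)^r$ has degree $\operatorname{rk}C\cdot\deg E-\deg\tau\cdot\deg_{y_1}\omega$. Hence
$$
\deg_{y_1}\omega\leq r\deg E-p\sum_{a\leq k}\deg\mathcal{H}^{a,2k-a}\leq cp,
$$
as required.
\end{proof}

\subsection{The position of an exceptional class}

\begin{proposition}\label{position}
Let $\lambda\in V_s$ be an exceptional class. The span $M_\lambda$ of its monodromy orbit is an admissible subspace, and $q:=\dim F^{k+1}M_\lambda$ is positive. For almost all primes $\pp$ of a field of definition:

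{\rm (i)} the section $u_\lambda$ lies in $C$ modulo $\pp$ and $(t)^p$;

{\rm (ii)} the intersection of $C_s$ with the reduction $\overline{M}_\lambda$ has codimension at least $q$ in $\overline{M}_\lambda$.
\end{proposition}

\begin{proof}
By the K\"unneth formula and Poincar\'e duality,
\begin{equation}\label{kunneth}
H^{2d}(X_s\times X_s)(d)=\bigoplus_j\operatorname{End}H^j(X_s).
\end{equation}
So Lemma \ref{hodge} (ii) shows that the commutant of the monodromy in $\operatorname{End}V_s$ is admissible. The commutant $\mathcal{E}$ of this algebra is then admissible as well. The monodromy is semisimple \cite[Th\'eor\`eme 4.2.6]{De}, so it spans $\mathcal{E}$ over $\mathbb{C}$. Therefore $M_\lambda=\mathcal{E}\lambda$ is admissible. If $q$ were $0$, then $M_\lambda$ would have type $(k,k)$, and $\lambda$ would have a finite orbit by Lemma \ref{hodge} (iii).

Since $\lambda=p^{-k}\varphi_\pp\lambda$, its reduction lies in $C_s$ by (\ref{mazur}). The coefficients of $u_\lambda$ of degree less than $p$ are integral. The image of $u_\lambda$ in $V_\kappa/C$ modulo $(t)^p$ vanishes at $t=0$ and is horizontal modulo $(t)^{p-1}$. If this image were non-zero, its lowest homogeneous term would have a degree between $1$ and $p-1$, and all the partial derivatives of that term would vanish. This contradicts Euler's identity, and (i) follows.

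For almost all $\pp$, the lattice of $V_s$ is the direct sum of its intersections with $M_\lambda$ and $M_\lambda^{\perp}$, and both are stable under $\varphi_\pp$. Choose bases $(x_i)$ and $(x_i')$ of the first one with $\varphi_\pp x_i=p^{a_i}x_i'$. By (\ref{mazur}), $C_s\cap\overline{M}_\lambda$ is spanned by the $x_i'$ with $a_i\leq k$, and $\overline{F^{k+1}V_s}\cap\overline{M}_\lambda$ is spanned by the $x_i$ with $a_i>k$. The latter space has dimension at least $q$, which proves (ii).
\end{proof}

\section{A zero estimate}

\subsection{Degenerate sets}

\begin{definition}
Let $e,\theta\geq1$ be integers. A finite set $\Lambda$ of exceptional classes is \emph{$(e,\theta)$-degenerate} if, for arbitrarily large integers $D$, there is $P\in\mathcal{P}(\theta D,e)$ such that the series $P_\lambda$, for $\lambda\in\Lambda$, all lie in $(t)^D$ but are not all zero.
\end{definition}

We will combine the Wronskian argument of Shidlovsky's lemma with the following theorem of Waldschmidt and Skoda \cite{Wa}, \cite{Sk}. If a non-zero polynomial of degree at most $a$ vanishes to order at least $b\geq1$ at each point of a finite subset of $\mathbb{C}^n$, then this subset lies on a hypersurface of degree at most $na/b$.

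\begin{proposition}\label{zero}
Let $\Lambda$ be a set of exceptional classes, all of whose non-empty finite subsets are $(e,\theta)$-degenerate. Then the base points of $\Lambda$ lie on a hypersurface of degree at most $2n\theta(e+1)^{2r}$.
\end{proposition}

\begin{proof}
The conclusion concerns linear conditions on a finite-dimensional space, so we may assume that $\Lambda$ is finite and non-empty. Let $R\leq(e+1)^r$ be the number of monomials of degree $e$ in $u$. Take $P$ as in the definition, with $D$ large.

\begin{claim}
The base points of those $\lambda\in\Lambda$ with $P_\lambda\neq0$ lie on a hypersurface of degree at most $2n\theta R$.
\end{claim}

{\it Proof of the claim.} The derivations $\delta_i:=\Delta\partial_i+\sum_j(G_iu)_j\,\partial/\partial u_j$ satisfy $(\delta_iQ)_\lambda=\Delta(s+t)\,\partial Q_\lambda/\partial t_i$. Let $\mathcal{M}$ be the $\Qb(y)$-vector space spanned by the images of $P$ under all words in the $\delta_i$. The span of the words of length at most $j$ increases strictly with $j$ until it equals $\mathcal{M}$. So $\mathcal{M}$ has a basis $P_1,\dots,P_w$, with $w\leq R$, given by words of length less than $R$. We have $P_j\in\mathcal{P}(\theta D+cR,e)$ and $(P_j)_\lambda\in(t)^{D-R}$. Let $H(y)$ be a non-zero $w\times w$ minor of the matrix of coefficients of the $P_j$, regarded as forms in $u$. Then $\deg H\leq R(\theta D+cR)$.

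The sections of $\operatorname{Sym}^eV^{\vee}$ which lie in $\mathcal{M}$ form a horizontal coherent subsheaf on $U_{\Qb}$, hence a sub-bundle \cite[Proposition 8.8]{Ka1}. Suppose that $P_\lambda\neq0$, and let $Q_1,\dots,Q_w$ be a basis of this sub-bundle over the local ring at the base point $s$. The series $(Q_l)_\lambda$ satisfy a linear differential system which is non-singular at $t=0$, and they are not all zero. Hence one of them is a unit.

Write $P_j=\sum_l a_{jl}Q_l$. By Cramer's rule $\det(a_{jl})$ vanishes to order at least $D-R$ at $s$. So does $H$, which is a multiple of it in the local ring. The theorem of Waldschmidt and Skoda gives a hypersurface of degree at most $nR(\theta D+cR)/(D-R)$, and this is at most $2n\theta R$ for large $D$. \hfill$\Box$

Now replace $\Lambda$ by the subset on which $P_\lambda=0$. This strictly enlarges the $\Qb(y)$-vector space of forms $Q$ of degree $e$ in $u$ such that $Q_\lambda=0$ for all $\lambda\in\Lambda$. After at most $R$ repetitions $\Lambda$ is empty, and we take the union of the hypersurfaces obtained.
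\end{proof}

\section{Exceptional points of bounded height}

\subsection{The determinant}\label{det}

Fix $B\geq0$ and a non-empty finite set $\Lambda$ of exceptional classes whose base points have height at most $B$. Let $L\supseteq K$ be a number field over which the classes, their base points and the $M_\lambda$ are defined. We take $L$ large enough that, for each $\lambda$, the $L$-points of the fiber of $Z_\lambda$ over the base point span a space containing $M_\lambda$. The ideals $I_\lambda$ are defined over $L$. Put $I:=\bigcap_{\lambda\in\Lambda}I_\lambda\subseteq L[y,u]$.

Choose a monomial order which compares the degrees in $y$ first. Let $\mathcal{S}(N,e)$ be the set of monomials in $\mathcal{P}(N,e)$ which are not leading monomials of elements of $I$. The reduced Gr\"obner basis of $I$ is homogeneous in $u$, and division by it does not raise the degree in $y$. So $\mathcal{S}(N,e)$ is a basis of the image of $\mathcal{P}(N,e)$ modulo $I$. For almost all primes $\pp$ of $L$ the Gr\"obner basis has coefficients in the local ring $\OO_\pp$. For these $\pp$ the same statement holds over $\OO_\pp$, for all $N$ and $e$, in the ring
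$$
A_\pp:=\OO_\pp[y,u]/(I\cap\OO_\pp[y,u]).
$$

Suppose that $\Lambda$ is \emph{not} $(e,\theta)$-degenerate. We keep $\Lambda,e,\theta$ fixed, let $D$ tend to infinity, and put
$$
N:=\theta D,\qquad m:=\#\mathcal{S}(N,e)\geq1.
$$
Let $J$ be the matrix with a column for each $P\in\mathcal{S}(N,e)$, consisting of the coefficients of degree less than $D$ of all the $P_\lambda$. For large $D$ it has rank $m$, by our assumption. Choose a non-zero $m\times m$ minor $\Theta$ of $J$. Applying Proposition \ref{height} to each of its rows, we get
$$
h(\Theta)\leq m\Big(c_1\big(N(B+1)+D\log e\big)+O(1)+\log m\Big).
$$
Here $\log m=O(\log D)$. Since $h(\Theta)=h(\Theta^{-1})$, we obtain the following.

\begin{lemma}\label{product}
Let $\gamma_p\geq0$ be numbers such that $\Theta$ is divisible by $p^{m\gamma_p}$ at every prime of $L$ above $p$, for all $p$ in some set. Then, summing over this set,
$$
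\sum_p\gamma_p\log p\leq c_1\big(N(B+1)+D\log e\big)+O(\log D).
$$
\end{lemma}

We will use only primes $p>D$. For large $D$ these are unramified in $L$, the matrix $J$ is integral at them, and they avoid all the finite sets of primes excluded above. In particular, the dependence of those sets on $\Lambda$ does no harm.

\subsection{The unlikely case}\label{unlikely}

Let $V'$ be the orthogonal complement of the monodromy invariants in $V$ over $U$. By the proof of Lemma \ref{hodge} (ii), it is a horizontal sub-bundle defined over $K$.

\begin{proposition}\label{poly}
Assume that the Zariski closure of the monodromy group on $V'$ contains the special orthogonal group, and that $\operatorname{rk}F^{k+1}V'>n$. Then the base points of height at most $B$ of exceptional classes lie on a hypersurface of degree at most $c(B+1)^{2nr}$.
\end{proposition}

\begin{proof}
Shrinking $U$ only adds a fixed hypersurface, so we may assume that $V'$ is spanned by the first $r'$ basis vectors. The projection to $V'$ of an exceptional class is exceptional, by Lemma \ref{hodge}. We may therefore consider only classes in $V'$. By Proposition \ref{zero}, it is enough to find $e\leq c(B+1)^n$ for which every set $\Lambda$ of such classes, as in \S\ref{det}, is $(e,1)$-degenerate. Suppose that $\Lambda$ is not $(e,1)$-degenerate, so that $N=D$.

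A non-zero Hodge class is not isotropic, and $\langle u_\lambda,u_\lambda\rangle$ is constant. Hence, for $\lambda\in\Lambda$, the cone over the monodromy orbit of each value of $u_\lambda$ is Zariski dense in the fiber of $V'$. It follows that $M_\lambda=V'_s$ and $I=(u_{r'+1},\dots,u_r)$. Therefore
$$
m=\binom{D+n}{n}\binom{e+r'-1}{r'-1}\geq c^{-1}D^ne^{r'-1}.
$$

Let $\pp$ be a prime above $p>D$. We bound the rank of $J$ modulo $\pp$, working over $\overline{\mathbb{F}}_p$. By Proposition \ref{position} (ii), there are $n+1$ linear combinations of the forms of Proposition \ref{degree} whose restrictions to $V'$ are independent at the reduction of every base point. After a constant change of the coordinates $u_1,\dots,u_{r'}$, their minor $\mu(y)$ in the first $n+1$ coordinates is non-zero at all these points.

By Proposition \ref{position} (i), the forms vanish on each $u_\lambda$ modulo $\pp$ and $(t)^D$. Eliminate $u_1,\dots,u_{n+1}$ by Cramer's rule. We find that, for $P\in\mathcal{S}(D,e)$, the polynomial $\mu^eP$ agrees on all these truncated sections with a single form of degree $e$ in $u_{n+2},\dots,u_{r'}$, of degree at most $D+(n+1)c_2ep$ in $y$. Since $\mu$ is a unit at the base points, the rank of $J$ modulo $\pp$ is at most
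$$
c\,(ep)^ne^{r'-n-2}\leq c\,m\,(p/D)^ne^{-1}.
$$

So there is a constant $\eta>0$, depending only on the family, such that this rank is at most $m/2$ for $D<p\leq\eta e^{1/n}D$. For these $p$ we can take $\gamma_p=1/2$ in Lemma \ref{product}. Dividing by $D$, letting $D\to\infty$ and using the prime number theorem, we find
$$
\tfrac12(\eta e^{1/n}-1)\leq c_1(B+1+\log e).
$$
This is false for $e=\lfloor c(B+1)^n\rfloor$ if $c$ is large enough.
\end{proof}

\begin{corollary}\label{pencil}
Consider a Lefschetz pencil of surfaces of degree at least $5$ in $\mathbb{P}^3$, defined over $\Qb$, and let $b_2$ be the second Betti number of its smooth members. The number of $s\in\mathbb{P}^1(\Qb)$ with $h(s)\leq B$ for which $X_s$ is smooth and has Picard number greater than $1$ is at most $c(B+1)^{2b_2}$.
\end{corollary}

\begin{proof}
Here $n=k=1$ and $V'$ is the primitive cohomology. The monodromy is Zariski dense in its orthogonal group \cite{Be}, and $F^2V'$ has rank at least $4$. A non-zero primitive divisor class is exceptional, so Proposition \ref{poly} applies.
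\end{proof}

\subsection{The general case}

In general we can count on only one equation of $C$. We make up for this by using its powers, and primes which are small compared with $N$.

\begin{proposition}\label{general}
The base points of height at most $B$ of exceptional classes lie on a hypersurface of degree at most $\exp(c(B+1))$.
\end{proposition}

\begin{proof}
Let $e\geq3$ and $\theta:=c_2e$, and suppose that a set $\Lambda$ as in \S\ref{det} is not $(e,\theta)$-degenerate. We will show that $\log e\leq c(B+1)$. The statement then follows from Proposition \ref{zero}, applied to the first $e$ which violates this inequality.

\begin{claim}\label{nzd}
For almost all $\pp$ there is $\ell\in\OO_\pp[y,u]$, linear in $u$ and of degree at most $c_2p$ in $y$, whose reduction vanishes on $C$ and is not a zero divisor in $A_\pp/\pp A_\pp$.
\end{claim}

{\it Proof of the claim.} The scheme defined by $I$ is the reduced union of the geometrically integral varieties $Z_\lambda$. For almost all $\pp$, the ring $A_\pp/\pp A_\pp$ is therefore reduced, its spectrum is the union of the reductions $\overline{Z}_\lambda$, and these are integral \cite[9.7.7]{EGA}. So we need a form which vanishes identically on none of the $\overline{Z}_\lambda$.

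Let $s$ be the base point of $\lambda$. By the choice of $L$, for almost all $\pp$ the span of the fiber of $\overline{Z}_\lambda$ over $s$ contains $\overline{M}_\lambda$. By Proposition \ref{position} (ii), this fiber is not contained in $C_s$. Hence, in the span of the forms of Proposition \ref{degree} over the residue field of $\pp$, those which vanish on $\overline{Z}_\lambda$ form a proper subspace. If $p>\#\Lambda$, these subspaces do not cover the whole space. We lift a form which lies outside all of them. \hfill$\Box$

\begin{claim}\label{count}
If $j\geq e/2$, then $\#\mathcal{S}(N/2,j)\geq2^{-n-r}m$.
\end{claim}

{\it Proof of the claim.} At least $2^{-n-r}m$ of the monomials in $\mathcal{S}(N,e)$ have the same exponents modulo $2$. Halve their exponents, rounding down. The resulting monomials are distinct and divide the original ones, so they belong to $\mathcal{S}(N/2,j_0)$ for a single $j_0\leq e/2$. Moreover $\#\mathcal{S}(N/2,j)$ is non-decreasing in $j$. Indeed, a constant linear form in $u$ which vanishes at no $\lambda\in\Lambda$ is not a zero divisor modulo $I$. \hfill$\Box$

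Let $D<p\leq eD/2$, let $\pp$ lie above $p$, and put
$$
g:=\lfloor eD/(2p)\rfloor .
$$
Then $eD/(4p)\leq g\leq e/2$ and $c_2pg\leq N/2$. Take $\ell$ from Claim \ref{nzd}, and consider the elements $\ell^gQ$ of $A_\pp$, for $Q\in\mathcal{S}(N/2,e-g)$. They lie in the free $\OO_\pp$-module with basis $\mathcal{S}(N,e)$. They are independent modulo $\pp$, because $\ell$ is not a zero divisor there. So they are part of another basis of this module, and passing to that basis multiplies $\Theta$ by a unit.

By Proposition \ref{position} (i), the coefficients of $\ell_\lambda$ of degree less than $D$ are divisible by $p$. Hence the column belonging to $\ell^gQ$ is divisible by $p^g$. The other columns are integral. By Claim \ref{count}, we can apply Lemma \ref{product} with
$$
\gamma_p=2^{-n-r-2}\,eD/p.
$$
By Mertens' theorem, $\sum_{D<p\leq eD/2}(\log p)/p\geq\log e-5$. Dividing by $eD$ and letting $D\to\infty$, we obtain
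$$
2^{-n-r-2}(\log e-5)\leq c_1\big(c_2(B+1)+1\big),
$$
which is the required bound.
\end{proof}

\subsection{Arbitrary bases and powers of the fibers}\label{powers}

We return to the family $f:X\to S$ of the introduction. One cohomology group detects the exceptional cycles on all the powers of a fiber.

\begin{lemma}\label{four}
Let $s\in S(\Qb)$. If some power of $X_s$ has an admissible class with an infinite monodromy orbit, then $H^{4d}(X_s^4)$ contains such a class.
\end{lemma}

\begin{proof}
Let $\xi\in H^{2k}(X_s^{\nu})$ be the given class, and let $\mathfrak{g}$ be the Lie algebra (\ref{kunneth}). It acts by derivations on $H^{2k}(X_s^{\nu})$ through the K\"unneth formula. The map $\mathfrak{g}\to H^{2k}(X_s^{\nu})(k)$ which sends $a$ to $a\xi$ respects the Hodge structures and almost all $\varphi_\pp$. So its kernel $\mathfrak{h}$ is admissible. By Lemma \ref{hodge} (i), the orthogonal projector onto $\mathfrak{h}$ is a morphism of Hodge structures which commutes with almost all $\varphi_\pp$. Since $\operatorname{End}\mathfrak{g}$ is a K\"unneth factor of $H^{4d}(X_s^4)(2d)$, this projector is an admissible class.

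Suppose that its orbit is finite. Then a subgroup of finite index of the monodromy group normalizes $\mathfrak{h}$. This subgroup preserves the rational subspace of $H^{2k}(X_s^{\nu})$ annihilated by $\mathfrak{h}$, which contains $\xi$. The operator which acts as $a-b$ on each $H^{a,b}(X_s)$ annihilates $\xi$, so it lies in $\mathfrak{h}_{\mathbb{C}}$. Hence the subspace has type $(k,k)$. By Lemma \ref{hodge} (iii) the orbit of $\xi$ is finite, a contradiction.
\end{proof}

\begin{theorem}\label{main}
Let $S$ be a smooth irreducible locally closed subvariety of positive dimension of a projective space over $\Qb$, and let $f:X\to S$ be smooth and projective of pure relative dimension. There is a constant $c$ such that, for every $B\geq0$, the exceptional points $s\in S(\Qb)$ with $h(s)\leq B$ lie on a hypersurface of degree at most $\exp(c(B+1))$ which does not contain $S$. The same holds if algebraic cycles are replaced by admissible classes in the definition of an exceptional point.
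\end{theorem}

\begin{proof}
If $d=0$ all orbits are finite, so we assume that $d\geq1$. Choose a linear projection $\pi$ which is a finite morphism from the closure of $S$ onto $\mathbb{P}^n$. There is a dense principal open $U\subseteq\mathbb{A}^n$ whose inverse image $S'$ is contained in $S$ and is \'etale over $U$. The fourth fiber power of $X$ over $S'$ is smooth and projective over $U$. We descend it to a number field and shrink $U$, so that we are in the situation of \S\ref{setup}, in cohomological degree $4d$.

Let $s\in S'(\Qb)$ be one of the points in question. Then $X_s^4$ is open and closed in the fiber over $\pi(s)$. The class given by Lemma \ref{four}, extended by zero, is an exceptional class with base point $\pi(s)$. Also $h(\pi(s))\leq B+c$. By Proposition \ref{general}, the points $\pi(s)$ lie on a hypersurface of degree at most $\exp(c(B+1))$. We add to it the complement of $U$ in $\mathbb{P}^n$, and pull back its equation by the linear forms which define $\pi$.
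\end{proof}

\begin{corollary}
Suppose that $S$ is a curve. There is a constant $c$ such that the number of exceptional points of height at most $B$ is at most $\exp(c(B+1))$, and every exceptional point satisfies
$$
h(s)\geq c^{-1}\log[\mathbb{Q}(s):\mathbb{Q}]-1.
$$
\end{corollary}

\begin{proof}
The first statement follows from B\'ezout's theorem. Whether the orbit of a cycle class is infinite can be tested in \'etale cohomology. So the conjugates of an exceptional point over a field of definition of the family are exceptional. They have the same height, and the second statement follows.
\end{proof}

\begin{remark}\label{sharp}
The exponential bound is optimal up to the value of $c$. Let $X$ be the product of the Legendre family with a fixed elliptic curve $E_0$ over $\Qb$ without complex multiplication. For a prime $l$, there are $l+1$ non-isomorphic curves $l$-isogenous to $E_0$. Their Faltings heights exceed that of $E_0$ by at most $\frac12\log l$, so their Legendre parameters have height $O(\log l)$. The graphs of the isogenies make all these parameters exceptional.
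\end{remark}

\end{document}
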